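\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand\br{\mathbb{R}}
\newcommand\ve{\varepsilon}
\newcommand\id{\mathrm{id}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\scal{\operatorname{scal}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\diag{\operatorname{diag}}
\newcommand\h{\mathfrak h}
\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}
\newcommand\n{\nabla}
\newcommand\db{\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Complete Einstein metrics on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

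\begin{abstract}
We prove that every connected non-compact manifold of any dimension $n\ge 4$ carries a complete Einstein metric of negative scalar curvature and bounded geometry. The metric is a limit of Poincar\'e--Einstein metrics built one handle at a time. The essential case is that of a handle of index $n-1$. To treat it, we construct Einstein extensions with two asymptotically hyperbolic ends for a class of solvable Lie groups, and we use these groups to interpolate between a product of low-dimensional hyperbolic spaces and real hyperbolic space. In the gluing, unique continuation at infinity replaces non-degeneracy of the models. We also show that every compact connected manifold with non-empty boundary, of dimension at least four, becomes Poincar\'e--Einstein after finitely many unknotted arcs are drilled out.
\end{abstract}

\maketitle

\section{Introduction}

Which manifolds carry Einstein metrics is a basic question of Riemannian geometry \cite{Bes}. A complete non-compact Einstein manifold has non-positive scalar curvature, and the Ricci flat ones obey strong topological restrictions. A general existence theorem can therefore only be expected in the negative case. Lohkamp \cite{Lo} showed that every manifold of dimension at least three has a complete metric whose Ricci curvature is pinched between two negative constants. Einstein metrics, however, are real analytic and cannot be modified locally.

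The homogeneous negative Einstein manifolds are solvmanifolds \cite{BL}, and a cocompact connected group of isometries gives only their products with compact manifolds \cite{MW}. To leave the homogeneous setting, Alekseevsky and Nikolayevsky \cite{AN} extended an arbitrary Riemannian manifold $(N,g)$ by a field $D$ of symmetric endomorphisms, and asked when the metric $du^2+(\exp uD)^*g$ on $\br\times N$ is Einstein. This condition is still very rigid: in dimension four it forces local homogeneity. Analytic constructions are more flexible. They include the K\"ahler--Einstein metrics of Cheng and Yau \cite{CY}, deformations of Poincar\'e--Einstein metrics \cite{GL,Bi1,Lee}, and Einstein collars with arbitrary conformal infinity \cite{GS}. Mazzeo and Pacard \cite{MP} constructed boundary connected sums of Poincar\'e--Einstein manifolds and asked whether other surgeries are possible.

Our main result settles the existence question for non-compact manifolds.

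\begin{theorem}\label{th:open}
Every connected non-compact smooth manifold $M$ without boundary, of dimension $n\ge4$, admits a complete metric $g$ with $\Ric_g=-(n-1)g$. The metric can be chosen so that its curvature is bounded, and its injectivity radius is bounded from below, by positive constants depending only on $n$.
\end{theorem}

\begin{example}
For every manifold $N$ of dimension at least three, closed or not, $\br\times N$ has a complete Einstein metric. So does the complement of a point in any closed connected manifold of dimension at least four. No assumption is made on the fundamental group or on the ends of $M$, and $M$ may have infinite topological type. The theorem fails for $n=3$, as $\br\times S^2$ shows.
\end{example}

We obtain Theorem~\ref{th:open} by exhausting $M$ with compact domains of the following kind. We write $X^\circ$ for the interior of $X$. A tensor is $O(z^a)$ if it and each of its covariant derivatives are bounded in norm by a multiple of $z^a$.

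\begin{definition}\label{def:PE}
Let $X$ be a compact $n$-manifold with boundary. A metric $g$ on $X^\circ$ is \emph{asymptotically hyperbolic} if, on some collar $[0,z_0)\times\db X$,
\[
g=z^{-2}(dz^2+\gamma)+O(z^{3/2}),
\]
where $\gamma$ is a smooth metric on $\db X$ and the remainder is measured by the leading term. It is \emph{Poincar\'e--Einstein} if also $\Ric_g=-(n-1)g$.
\end{definition}

The leading term is the extension of $(\db X,\gamma)$ by $D=\id$. The exponent $3/2$ is only a convenience, since such Einstein metrics have the usual polyhomogeneous expansion in suitable coordinates \cite{BH}. By a \emph{drilling} of $X$ we mean the result of removing tubular neighbourhoods of finitely many small unknotted arcs with endpoints on $\db X$. Equivalently, it is a boundary connected sum of $X$ with copies of $S^{n-2}\times D^2$.

\begin{theorem}\label{th:compact}
Every compact connected manifold of dimension $n\ge4$ with non-empty boundary has a drilling which carries a Poincar\'e--Einstein metric.
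\end{theorem}

Throughout, $m=n-1$. The main difficulty lies in the handles of index $m$, which create homology in codimension one; by \cite{WY}, such homology is impossible when $\gamma$ has positive scalar curvature. The obvious model for such a handle is $dt^2+\cosh^2t\;b$, with $b$ hyperbolic. To use it we would need closed hyperbolic manifolds which contain large balls and embed in $\br^n$ as hypersurfaces, and we know none in high dimensions. Suitable \emph{products} of hyperbolic surfaces and three-manifolds do embed. We pass from product geometry to hyperbolic geometry through the following iterated extensions by derivations.

\begin{definition}\label{def:adm}
Let $\h$ be a metric Lie algebra with an orthonormal basis $e_i$ whose only possibly nonzero brackets are $[e_1,e_2]=ae_3$ and $[e_1,e_3]=be_2$, with $a,b\ge0$ (if $\dim\h<3$, set $a=b=0$). Let $D_1,\dots,D_r$ be diagonal derivations of $\h$ with $\Tr(D_iD_j)=0$ for $i\ne j$. Extend $\h$ orthogonally by commuting orthonormal vectors $f_1,\dots,f_r$ acting as $D_1,\dots,D_r$. The resulting metric Lie algebra, of dimension $m\ge3$, is \emph{admissible} if
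\[
2a^2\le1,\quad 2b^2\le 1,\quad \Tr D_j^2\le1,\quad \scal<-(m-1),\quad \Ric<0 .
\]
\end{definition}

In Section~\ref{s:solv} we prove that these algebras, which need not be Einstein, have Einstein extensions with two expanding ends.

\begin{theorem}\label{th:wall}
Let $S$ be the simply connected metric Lie group of an admissible algebra. Then $\br\times S$ has a complete metric $dt^2+g_t$ with Einstein constant $-m$, where the metrics $g_t=g_{-t}$ are left-invariant, $g_0$ is a multiple of the given metric, and $e^{-2t}g_t$ converges to a metric as $t\to\infty$.
\end{theorem}

In Section~\ref{s:hyp} we construct closed hypersurfaces of $\br^n$ which carry metrics locally close to admissible groups and containing large hyperbolic balls. Section~\ref{s:lin} contains a vanishing theorem for the linearised Einstein equation on our models. In Section~\ref{s:glue} we use it to attach pieces of codimension one and two to a Poincar\'e--Einstein manifold. Theorems~\ref{th:open} and~\ref{th:compact} are proved in Section~\ref{s:top}.

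\begin{remark}
Several ingredients have precedents. Removing a cokernel by varying the conformal infinity is an idea of Anderson \cite{An2}, used for gluing in \cite{MP}; the underlying unique continuation is studied in \cite{AH,Bi2}. We need a version which is uniform on manifolds of unbounded size, and we prove it directly. The black hole metrics of Section~\ref{s:lin} were used for gluing in \cite{An1,FP}. Slow variation of a hyperbolic model goes back to \cite{GT}, and varying the Lie bracket is standard in the theory of solvmanifolds \cite{La}. Other cohomogeneity one Einstein metrics with solvable symmetry appear in \cite{Th}.
\end{remark}

\section{Einstein extensions of solvable groups. Proof of Theorem~\ref{th:wall}}\label{s:solv}

We identify a metric Lie algebra with an orthonormal basis with its bracket $\mu\in\Lambda^2(\br^m)^*\otimes\br^m$. Let $S_\mu$ be the simply connected group and $\theta_\mu$ its Maurer--Cartan form, regarded as a coframe. For $P\in\mathrm{GL}(m)$, the coframe $P\theta_\mu$ has bracket $P.\mu=P\mu(P^{-1}\cdot,P^{-1}\cdot)$. The Ricci operator is an $\mathrm O(m)$-equivariant quadratic polynomial $\Ric(\mu)$ with values in symmetric matrices. We use this polynomial even when $\mu$ does not satisfy the Jacobi identity.

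For the algebras of Definition~\ref{def:adm}, the standard formula \cite[7.38]{Bes} shows that $\Ric$ is diagonal, with $\Ric f_j=-\Tr(D_j^2)f_j$ and
\begin{align}
\Ric|_{\h}&=\tfrac12\diag\big(-(a+b)^2,\,b^2-a^2,\,a^2-b^2,\,0,\dots,0\big)-\sum\nolimits_j(\Tr D_j)D_j,\label{eq:ric}\\
-\scal&=\tfrac12(a+b)^2+\sum\nolimits_j\big(\Tr D_j^2+(\Tr D_j)^2\big).\label{eq:scal}
\end{align}

A metric $dt^2+g_t$ with shape operator $W=\frac12g_t^{-1}g_t'$ has Einstein constant $-m$ exactly when
\begin{gather}
W'+(\Tr W)W=\Ric_{g_t}+m\,\id,\label{eq:evol}\\
(\Tr W)^2-\Tr W^2=\scal_{g_t}+m(m-1),\qquad \operatorname{div}W=d\Tr W.\label{eq:constr}
\end{gather}
For any $\mu$ with $\scal(\mu)<0$, let $P=P_\mu(t)$ solve
\begin{equation}\label{eq:ode}
\begin{gathered}
P'=WP,\qquad W'+(\Tr W)W=\Ric(P.\mu)+m\,\id,\\
W(0)=0,\qquad P(0)=\Big(\frac{-\scal(\mu)}{m(m-1)}\Big)^{1/2}\id .
\end{gathered}
\end{equation}
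Then $P$ is even in $t$. If $\mu$ is a Lie bracket, the metric
\[
g^\mu=dt^2+|P_\mu(t)\theta_\mu|^2
\]
satisfies \eqref{eq:evol}, and it satisfies \eqref{eq:constr} at $t=0$. By the contracted Bianchi identity, the defects in \eqref{eq:constr} solve a homogeneous linear system of ordinary differential equations. Hence $g^\mu$ is Einstein. If $\mu$ itself is Einstein, then $g^\mu=dt^2+\cosh^2t\;g_0$, where $g_0$ has Einstein constant $-(m-1)$.

Theorem~\ref{th:wall} now follows from the next lemma.

\begin{lemma}\label{l:ode}
For all $\mu$ near an admissible bracket, $P_\mu$ is defined on $\br$, and
\[
e^{-t}P_\mu(t)=P_\mu^\infty+O(e^{-2t})\qquad(t\to\infty),
\]
with $P_\mu^\infty$ invertible and smooth in $\mu$. The estimate holds for all derivatives in $t$ and $\mu$, locally uniformly in $\mu$.
\end{lemma}

\begin{proof}
First let $\mu$ be admissible. By \eqref{eq:ric}, $P$ and $W$ stay diagonal. So $\mu_t=P.\mu$ has the same form as $\mu$, with $a,b$ and each $D_j$ multiplied by positive functions of $t$. Let $y(t)$ be any nonzero one among the quantities $\Tr D_j^2$, $2a^2$, $2b^2$ of $\mu_t$. Admissibility and the choice of $P(0)$ give $y(0)<m$. We claim that
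\begin{equation}\label{eq:yp}
y'=-2py,\qquad p'+(\Tr W)p\ge m-y,\qquad p(0)=0,
\end{equation}
where $p$ is a combination of entries of $W$.

For $y=\Tr D_j^2$, take the entry corresponding to $f_j$; then equality holds. For $y=2a^2$, take $p=W_{11}+W_{22}-W_{33}$. As the $D_j$ are derivations, their contributions cancel, and
\[
p'+(\Tr W)p=m-\tfrac12(a+b)^2+b^2-a^2=m-2a^2+\tfrac12(a-b)^2.
\]
The case $y=2b^2$ is symmetric.

By \eqref{eq:yp}, $p>0$ and $y$ decreases for $t>0$. Thus $\mu_t$ is bounded, and $-m(m-1)\le\scal(\mu_t)\le0$ by \eqref{eq:scal}. Since $(\Tr W)'+(\Tr W)^2=m^2+\scal(\mu_t)$, we get $0\le\Tr W\le m$, and the solution exists for all $t\ge0$. Now \eqref{eq:yp} gives $p\ge c>0$ for $t\ge1$, so $\mu_t\to0$. Consequently $\Tr W\to m$ and $W\to\id$.

The pair $(\mu_t,W)$ solves an autonomous polynomial system. Its linearisation at $(0,\id)$ has eigenvalue $-1$ in the $\mu$-directions, and eigenvalues $-m$ and $-2m$ in the $W$-directions. The basin of attraction of this point is therefore open. In the basin, $\mu_t$ and $W-\id$ decay exponentially together with their derivatives with respect to the initial data. The equation for $\mu_t$ improves this to $\mu_t=O(e^{-t})$. As $\Ric$ is quadratic and $m\ge3$, we obtain $W-\id=O(e^{-2t})$. Integrating $(e^{-t}P)'=(W-\id)e^{-t}P$ proves the lemma.
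\end{proof}

\section{Hypersurfaces modelled on solvable groups}\label{s:hyp}

\subsection{Changing the bracket inside a compact set}

Let $\cF$ be a compact set of admissible brackets. We say that a coframe $\theta$ is \emph{$\ve$-modelled on $\cF$} if the following holds at every point $p$. For some $\mu\in\cF$ there is an embedding of the ball of radius $1/\ve$ in $S_\mu$, taking its centre to $p$, under which $\theta$ is $\ve$-close to $\theta_\mu$ in $C^{[1/\ve]}$.

Write $\mu\rightsquigarrow\mu'$ if, for all $\ve,R>0$, there is a coframe on $S_\mu$ which is $\ve$-modelled on $\cF$, equals $\theta_\mu$ outside a compact set, and contains an exact copy of the ball of radius $R$ in $(S_{\mu'},\theta_{\mu'})$. This relation is transitive: choose the second modification first, and make the ball in the first one large enough to contain it.

\begin{lemma}\label{l:moves}
Let $\mu_s$, $s\in[0,1]$, be a continuous path in $\cF$ of one of the following types.
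\begin{enumerate}[label=\emph{(\roman*)}]
\item One derivation $D_j$ is replaced by $D_j+sA$, where $A$ is a diagonal derivation of $\h$.
\item $\mu_s=P_s.\mu_0$ for $s<1$, where $P_s$ is smooth in $s\in[0,1)$ and $P_0=\id$.
\end{enumerate}
Then $\mu_0\rightsquigarrow\mu_1$.
\end{lemma}

\begin{proof}
Our algebras are completely solvable. So the exponential map is a diffeomorphism, and in exponential coordinates $\theta_\mu$ depends smoothly on $\mu$. We use compactly supported functions $\zeta\colon S_{\mu_0}\to[0,1]$ which equal $1$ on a given compact set and have any given number of derivatives as small as we wish.

(i) The $f_j$-component of $\theta_{\mu_0}$ is $dv$ for a homomorphism $v\colon S_{\mu_0}\to\br$. Multiply the $\h$-component of $\theta_{\mu_0}$ by $\exp(-\phi A)$, where $\phi$ is a function. As $\exp(-\phi A)$ is an automorphism of $\h$ commuting with all the $D_i$, the only change in the structure equations is that $D_j\,dv$ becomes $D_j\,dv+A\,d\phi$. For $\phi=sv+\mathrm{const}$ we thus get a copy of $(S_{\mu_s},\theta_{\mu_s})$.

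Given a small $\ve'>0$, choose $\varphi\in C_c^\infty(\br)$ with $\varphi(v)=v$ for $|v|\le R$, with $-\ve'\le\varphi'\le1$, and with $|\varphi^{(i)}|\le\ve'$ for $2\le i\le1/\ve'$. Then put $\phi=\zeta\,\varphi(v)$, choosing $\zeta$ after $\varphi$. On a ball of radius $2/\ve$ for the new coframe, $\phi$ is as close as we wish to $sv+\mathrm{const}$, for some $s\in[-\ve',1]$. Negative values of $s$ give brackets close to $\mu_0$. Where $\zeta=1$ and $|v|\le R$, the coframe is exactly that of $\mu_1$.

(ii) For $s<1$, the coframes $P_{s\zeta}\theta_{\mu_0}$ show that $\mu_0\rightsquigarrow\mu_s$. Given $\ve$ and $R$, interpolate between $\theta_{\mu_s}$ and $\theta_{\mu_1}$ in exponential coordinates by a fixed cutoff function, so as to obtain $\theta_{\mu_1}$ on the ball of radius $R$. For $s$ close to $1$ the result is $\ve$-modelled on $\cF$. Insert it into a sufficiently large ball of $S_{\mu_s}$.
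\end{proof}

\subsection{Lowering the rank}

Call an algebra of Definition~\ref{def:adm} \emph{basic of rank $r$} if $\h$ is abelian and $D_1,\dots,D_r$ are orthonormal for the trace form, with $\id$ in their span. By \eqref{eq:ric} it has $\Ric=-\id$, so it is admissible. A product of $r$ real hyperbolic spaces with Einstein constant $-1$ is basic of rank $r$. A basic algebra of rank one gives real hyperbolic space.

\begin{lemma}\label{l:rank}
A basic algebra of rank $r\ge2$ can be joined to a basic algebra of rank $r-1$ by five paths of admissible brackets, each of one of the types in Lemma~\ref{l:moves}.
\end{lemma}

\begin{proof}
Put $l=m-r$, so that $l\ge r\ge2$, and let $A=2^{-1/2}\diag(1,-1,0,\dots,0)$. Choose the $f_j$ so that $D_1=l^{-1/2}\id$, $\Tr(D_2A)\ge0$, and $\Tr(D_jA)=0$ for $j\ge3$. Then $D_2,\dots,D_r$ are trace-free. Along each path below, the derivations stay pairwise orthogonal and of norm at most one, and $2a^2,2b^2\le1$. We check the other two conditions by \eqref{eq:ric} and \eqref{eq:scal}.

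\emph{Path 1.} Move $D_2$ linearly to $A$. Its squared norm stays at least $\frac12$. Hence $-\scal\ge m-\frac12$ and $\Ric<0$.

\emph{Path 2.} Rename $f_2$ as $e_1$ and include it in $\h$, which now has dimension $l+1$. Rotate the first two old basis vectors by $\pi/4$ to get $e_2,e_3$ with $a=b=2^{-1/2}$. The remaining derivations vanish on $e_1$ and are scalar on the span of $e_2,e_3$. Let $b\to0$ with $a$ fixed, by shrinking $e_1$ and $e_3$ by the same factor. Along this path $-\scal\ge m-\frac34$. The Ricci eigenvalues of $e_1$ and $e_3$ are at most $-\frac14$ and $-\frac34$, and the others are at most $-1$.

\emph{Path 3.} Move $D_1=l^{-1/2}\diag(0,1,\dots,1)$ linearly to the derivation
\[
D_1'=(l+\tfrac23)^{-1/2}\diag(\tfrac23,\tfrac23,\tfrac43,1,\dots,1).
\]
We have $\Tr D_1'^2=1$, $(\Tr D_1')^2=l+\frac23$ and $\Tr(D_1D_1')\ge\sqrt3/2$. So on the segment the squared norm exceeds $\frac9{10}$, the trace is at least $l^{1/2}$, and the third entry is at least $l^{-1/2}$. Hence $\Ric<0$ and $-\scal\ge(r-2)+\frac9{10}+l+\frac14>m-1$.

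\emph{Path 4.} Let $a\to0$ by shrinking $e_1$. Then $-\scal\ge m-\frac13$ and $\Ric<0$.

\emph{Path 5.} Now $\h$ is abelian. Move $D_1'$ linearly to $(l+1)^{-1/2}\id$. The entries stay positive and the squared norm again exceeds $\frac9{10}$. Hence $\Ric<0$ and $-\scal\ge(r-2)+\frac9{10}+l+\frac23>m-1$. The endpoint is basic of rank $r-1$.
\end{proof}

\subsection{Closing up}

Fix a basic bracket $\mu_*$ for which $S_{\mu_*}$ is a product of hyperbolic planes and at most one hyperbolic three-space. From now on, $\cF$ is the union of the finitely many paths by which Lemma~\ref{l:rank} joins $\mu_*$ to a basic bracket $\mu_{\mathrm{hyp}}$ of rank one. By Lemma~\ref{l:moves}, $\mu_*\rightsquigarrow\mu_{\mathrm{hyp}}$.

\begin{lemma}\label{l:embed}
Every bounded open subset of $S_{\mu_*}$ is isometric to an open subset of a closed connected manifold $H$ which is locally isometric to $S_{\mu_*}$ and embeds smoothly in $\br^{m+1}$. The injectivity radius of $H$ is bounded from below by a positive constant depending only on $m$.
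\end{lemma}

\begin{proof}
We use Scott's convex hull construction \cite{Sc}. Tile each factor by reflecting a compact right-angled pentagon or dodecahedron. Take a large ball centred inside a tile, and intersect all the half-spaces which contain it and are bounded by mirrors. A tile in the intersection is separated from the central one only by mirrors meeting the ball, and there are finitely many of these. So the intersection is a compact right-angled polytope.

Let $Q_0$ be the product of these polytopes, with facets $F_1,\dots,F_N$. Let $Q_j$ be the double of $Q_{j-1}$ along the preimage of $F_j$. As all angles are right, $H=Q_N$ is a closed manifold locally isometric to $S_{\mu_*}$. It covers a fixed compact orbifold, which gives the bound on the injectivity radius.

The interior $Q_j^\circ$ is the double of a smooth manifold with boundary $Y$ whose interior is $Q_{j-1}^\circ$. If $\ell$ is a boundary defining function of $Y$, this double is diffeomorphic to $\{(y,x):x^2=\ell(y)\}$. That is a two-sided hypersurface in $Y^+\times\br$, where $Y^+\cong Y^\circ$ is $Y$ with an open collar added. Thus $Q_j^\circ\times\br$ embeds in $Q_{j-1}^\circ\times\br$. By induction, $H\times\br$ embeds in $Q_0^\circ\times\br\cong\br^{m+1}$.
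\end{proof}

For a large integer $T$, take a coframe $\theta$ given by $\mu_*\rightsquigarrow\mu_{\mathrm{hyp}}$, with $\ve=1/T$ and $R=4mT$. By Lemma~\ref{l:embed}, place the $T$-neighbourhood of the support of $\theta-\theta_{\mu_*}$ and of the hyperbolic ball inside a closed manifold $H_T$. Over this set define a metric on $\br\times H_T$ by
\begin{equation}\label{eq:approxwall}
dt^2+|P_{c(p)}(t)\theta|^2,
\end{equation}
where $c(p)$ is the bracket formed by the structure functions of $\theta$ at $p$. Let $b_T$ be the metric induced on $\{t=0\}$. Wherever $c(p)$ equals $\mu_*$ or $\mu_{\mathrm{hyp}}$, the metric \eqref{eq:approxwall} is $dt^2+\cosh^2t\;b_T$. We extend it by this formula over the rest of $H_T$. We have obtained the following.

\begin{proposition}\label{p:H}
The closed connected manifolds $H_T$ embed in $\br^n$, and $(H_T,b_T)$ contains a ball of radius $4T$ in the hyperbolic space of curvature $-1$. The metrics \eqref{eq:approxwall} have uniformly bounded geometry. As $T\to\infty$, each of their pointed limits based on $\{t=0\}$ is covered by $(\br\times S_\mu,g^\mu)$ for some $\mu\in\cF$.
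\end{proposition}

\section{The linearised Einstein equation}\label{s:lin}

\subsection{Preliminaries}

Put $E(g)=\Ric_g+mg$, and let $E'$ be its linearisation at $g$. Let $\Delta=\Tr\n^2$, let $\delta^*$ be the symmetrised covariant derivative and $\delta$ its adjoint, and set
\[
\beta=\delta+\tfrac12d\Tr,\qquad L=\n^*\n-2\mathring R,
\]
where $\mathring Rg=\Ric_g$. We identify vector fields with one-forms. The standard identities \cite{Bes,Bi1} are
\begin{equation}\label{eq:ident}
2E'h=Lh-2\delta^*\beta h+E(g)\circ h+h\circ E(g),\qquad 2\beta\delta^*=\n^*\n-\Ric .
\end{equation}
If $E(g)=0$, then also $\beta L=(\n^*\n+m)\beta$ and $\Tr L=(2m-\Delta)\Tr$.

\begin{lemma}\label{l:max}
Let $\Omega$ be an open subset of a complete manifold of bounded curvature. Let $\psi>0$ be a $C^2$ function on $\overline\Omega$ with $|d\log\psi|$ bounded and $\Delta\psi\le(V-c)\psi$, where $V$ is a function and $c>0$. Let $f\le C\psi$ be continuous, with $f\le0$ on $\db\Omega$. If $f$ is $C^2$ and $\Delta f\ge Vf$ wherever $f>0$, then $f\le0$.
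\end{lemma}

\begin{proof}
Where $v=f/\psi$ is positive, $\Delta v+2\langle d\log\psi,dv\rangle\ge cv$. If $\sup v>0$, this contradicts the Omori--Yau maximum principle \cite{Yau}.
\end{proof}

We shall change the boundary defining function, so we restate Definition~\ref{def:PE}. A \emph{compactification} consists of a smooth structure on the double of $X$ for which the reflection is smooth, an even metric $\bar g$ on the double, and an odd function $z$ with $z>0$ on $X^\circ$ and $|dz|_{\bar g}=1$ on $\db X$. Passing to normal coordinates for $\bar g$ shows that the asymptotically hyperbolic metrics are exactly the metrics
\begin{equation}\label{eq:AH}
g=z^{-2}\bar g+e,\qquad e=O(z^{3/2}).
\end{equation}
The formula for a conformal change of metric gives
\begin{equation}\label{eq:conf}
E(z^{-2}\bar g)=\Ric_{\bar g}+(n-2)\frac{\bar\n^2z}{z}+\Big(\frac{\bar\Delta z}{z}+m\frac{1-|dz|^2_{\bar g}}{z^2}\Big)\bar g .
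\end{equation}
By parity, $\bar\n^2z$ vanishes on $\db X$, and $1-|dz|_{\bar g}^2$ vanishes there to second order. So the right-hand side is a smooth function of $\bar g\in C^3$ with values in $C^1(X)$. In particular, it is $O(z^2)$ with respect to $g$.

A \emph{boundary variation} is a symmetric tensor $u=z^{-2}\bar u$, where $\bar u$ is even on the double and its normal-normal component vanishes on $\db X$. Adding a small smooth boundary variation preserves the form \eqref{eq:AH}. Let $\cC^j=z^{3/2}C^{j,1/2}(X^\circ,g)$ be the weighted H\"older spaces of symmetric two-tensors. By \eqref{eq:conf}, the map
\begin{equation}\label{eq:smooth}
(h,\bar u)\mapsto E(g+u+h)\quad\text{is smooth near zero from $\cC^2\times C^3$ to $\cC^0$.}
\end{equation}
Indeed, the difference between this map and $E(z^{-2}(\bar g+\bar u))$ is a smooth local expression vanishing when $e+h$ does.

\begin{definition}
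A Poincar\'e--Einstein metric, with a given compactification, is \emph{regular} if every element of $\cC^0$ has the form $Lh+2E'u$, with $h\in\cC^2$ and $u$ a smooth boundary variation.
\end{definition}

\subsection{The models}

We use two families of simply connected Einstein manifolds $Z=\br^q\times B$, which we call \emph{models}.

For $q=1$, the \emph{walls} are $(\br\times S_\mu,g^\mu)$ with $\mu\in\cF$. By compactness of $\cF$, there is $\lambda\in(0,1)$ such that the totally geodesic hypersurface $B=\{t=0\}$ of every wall has $\Ric_B\le-2\lambda$.

For $q=2$, let $(B,b)$ be the $(n-2)$-dimensional space form of curvature $-\kappa$, where $\kappa\in[0,1]$. Put $V(\rho)=\rho^2-\kappa-(1-\kappa)\rho^{3-n}$, and let $\rho(t)$ solve $\rho''=\frac12V'(\rho)$ with $\rho(0)=1$ and $\rho'(0)=0$. In polar coordinates $(t,\vartheta)$ on $\br^2$, the \emph{black hole} is
\begin{equation}\label{eq:bh}
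dt^2+\big(\rho'(t)/\rho''(0)\big)^2d\vartheta^2+\rho(t)^2\,b .
\end{equation}
Since $\rho'^2=V(\rho)$, this is the classical Einstein metric $V^{-1}d\rho^2+\mathrm{const}\cdot V\,d\vartheta^2+\rho^2b$; see \cite[Chapter~9]{Bes}. It is smooth at $t=0$ and depends smoothly on $\kappa$. For $\kappa=1$ we have $\rho=\cosh t$, and it is hyperbolic space.

In both families a connected Lie group $\Gamma$ acts isometrically on $Z$, and simply transitively on the level sets of $t$ in each end. For black holes, $\Gamma$ is the product of the circle and a simply transitive group of isometries of $B$. Thus each end has the form
\begin{equation}\label{eq:end}
[1,\infty)\times\Gamma,\qquad dt^2+e^{2t}\gamma_t,\qquad \gamma_t=\gamma+O(e^{-2t}),
\end{equation}
with $\gamma_t$ left-invariant. We compactify it using $z=e^{-t}$, and extend $z$ to a positive function of $t$ on $Z$. Fix the exponent $\nu=m-\frac54$. Since $\nu+\frac32>m$, the integral in the next statement converges.

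\begin{proposition}\label{p:van}
Let $Z$ be a model, and let $\Psi>0$ satisfy $|d\log\Psi|\le Cz$. Suppose that
\begin{enumerate}[label=\emph{(\alph*)}]
\item there is a function $\psi\ge\Psi$ on $Z$ with $|d\log\psi|$ bounded and $\Delta\psi\le2\psi$;
\item if $Z$ is a wall, there is a function $\psi_B\ge\Psi|_B$ on $B$ with $|d\log\psi_B|$ bounded and $\Delta_B\psi_B\le\lambda\psi_B$.
\end{enumerate}
Let $k$ be a symmetric two-tensor such that $Lk=0$, $|k|\le Cz^\nu\Psi$, and
\begin{equation}\label{eq:orth}
\int_Z\langle k,E'u\rangle=0
\end{equation}
for all smooth boundary variations $u$ compactly supported in the compactification. Then $k=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the gauge.} By interior estimates, all derivatives of $k$ satisfy the same bound as $k$. Kato's inequality gives $\Delta f\ge mf$ for $f=|\Tr k|$ and $f=|\beta k|$, wherever $f>0$. As $m>2$, Lemma~\ref{l:max} and (a) imply $\Tr k=0$ and $\beta k=0$. Hence $E'k=0$.

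On an end \eqref{eq:end}, put $g_t=e^{2t}\gamma_t$ and define $\xi=\alpha\,\db_t+Y$, with $Y$ tangent to $\Gamma$, by
\[
\alpha=-\int_t^\infty k(\db_t,\db_t)\,dt',\qquad
Y=-\int_t^\infty g_{t'}^{-1}\big(2k(\db_t,\cdot)|_{T\Gamma}-d_\Gamma\alpha\big)\,dt' .
\]
Since $\nu>1$, we have $|d_\Gamma\alpha|_\gamma\le Ce^{(1-\nu)t}\Psi$, and therefore $|\xi|\le Cz^\nu\Psi$. By construction, $\hat k=k-\delta^*\xi$ satisfies $\hat k(\db_t,\cdot)=0$. In Steps 2--4 we show that $\hat k=0$ as a distribution.

\emph{Step 2: reduction to analytic dependence on $\Gamma$.} Let $\varrho$ be the distance from a fixed point of $B$, pulled back to $Z$. Consider the Banach space $\mathcal V$ of all trace-free, divergence-free solutions of $Lk=0$ and \eqref{eq:orth} for which the norm $\sup z^{-\nu}e^{-A\varrho}|k|$ is finite. For large $A$ it contains our $k$. The group $\Gamma$ acts on $\mathcal V$ by bounded operators, and the map $k\mapsto\hat k$ is equivariant and continuous into distributions.

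The vectors with continuous orbit map form a closed invariant subspace, which contains every convolution of $k$ with a function in $C_c^\infty(\Gamma)$. By Nelson's theorem \cite{Ne}, in a strongly continuous representation of a Lie group on a Banach space the vectors with real analytic orbit map are dense. It is therefore enough to prove $\hat k=0$ for such vectors.

For such a vector, the components of $k$ in an invariant orthonormal frame extend holomorphically in the $\Gamma$-variables to a complex polydisc about any given point. The polydisc is independent of $t$, and on it the components and their $t$-derivatives are bounded by multiples of $e^{-\nu t}$. The same holds for $\xi$ and $\hat k$ on any smaller polydisc.

Write $\hat k=e^{2t}v$, where $v(t)$ is a symmetric tensor on $\Gamma$. As $E'\hat k=0$, we may linearise \eqref{eq:evol} and the first equation of \eqref{eq:constr} in the direction $\hat k$. Using $W=\id+O(e^{-2t})$, and eliminating the trace from the former equation by means of the latter, we obtain
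\begin{equation}\label{eq:fuchs}
v''+mv'=e^{-2t}(Q_1v'+Q_2v),\qquad \Tr_\gamma v'=e^{-2t}(Q_3v'+Q_4v).
\end{equation}
Here the $Q_i$ are left-invariant operators on $\Gamma$ with coefficients bounded in $t$. The operators $Q_1,Q_3$ have order zero, and $Q_2,Q_4$ have order at most two. Since $\nu+2=m+\frac34$, it follows that
\[
v=e^{-mt}v_0+O(e^{-(m+3/4)t}),\qquad \Tr_\gamma v_0=0,
\]
for a tensor $v_0$ on $\Gamma$. This expansion can be differentiated.

\emph{Step 3: $v_0=0$.} The linearised Einstein tensor $\mathcal Gh=E'h-\frac12(\Tr E'h)g$ is formally self-adjoint and divergence-free. Let $\eta$ be a compactly supported $\gamma$-trace-free tensor on $\Gamma$. Let $u$ be $e^{2t}\eta$ cut off to large $t$; this is a boundary variation. We have $\int\langle k,\mathcal Gu\rangle=0$ by \eqref{eq:orth}. Integration by parts gives $\int\langle\delta^*\xi,\mathcal Gu\rangle=0$, because $\nu+\frac32>m$. So $\int\langle\hat k,\mathcal Gu\rangle=0$, while $\mathcal G\hat k=0$.

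In Green's formula for $\mathcal G$, the integrand on a level set of $t$ is
\[
\tfrac12\big(\langle\n_t\hat k,u\rangle-\langle\hat k,\n_tu\rangle\big),
\]
plus bilinear terms containing the trace, the differential of the trace, or the divergence of $u$ or of $\hat k$. These three quantities are $o(1)$ for $u$ and $o(e^{-mt})$ for $\hat k$. Also $|\n_tu|=o(1)$. Letting $t\to\infty$ we get $\int_\Gamma\langle v_0,\eta\rangle_\gamma=0$. Hence $v_0=0$.

\emph{Step 4: $v=0$.} We use the classical argument for Fuchsian equations, compare \cite{BG}. Fix a polydisc of radius $r_0$ on which the above estimates hold, and an integer $j$. For $0\le l\le j$, put $a_l=m+\frac34+2l$. Let $N_l$ be the supremum of $e^{a_lt}(|v|+|v'|/a_l)$ over $t\ge1$ and over the polydisc of radius $r_0(1-l/2j)$.

By Cauchy's inequalities, on the next polydisc the right-hand side of the first equation in \eqref{eq:fuchs} is at most $Cj^2N_le^{-a_{l+1}t}$. Integrating twice from infinity gives $N_{l+1}\le Cj^2(l+1)^{-2}N_l$. Therefore
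\[
N_j\le C^jj^{2j}(j!)^{-2}N_0\le(Ce^2)^jN_0 .
\]
Letting $j\to\infty$, we see that $v=0$ for large $t$ on the polydisc of radius $r_0/2$. The tensor $k$ is real analytic by ellipticity. So is $\xi$, by its definition and Step~2. Hence $\hat k=0$ on the whole end.

\emph{Step 5: conclusion.} We return to the original $k$. On each end $\delta^*\xi=k$, so $\n^*\n\xi+m\xi=0$ by \eqref{eq:ident}. Thus $\xi$ is smooth, and $|\xi|+|\n\xi|\le C\Psi$ for $t\ge2$.

The equation $\delta^*\xi=k$ expresses $\n^2\xi$ linearly through $\xi$ and $\n k$. So $(\xi,\n\xi,1)$ is a parallel section for a real analytic linear connection over $Z$. On a simply connected manifold, local parallel sections of such a connection extend globally \cite[II.10]{KN}. Thus $\xi$ extends to $Z$, and $\delta^*\xi=k$ by analyticity. Integrating along the $t$-lines, we find that $|\xi|\le C\Psi$ on the given end and within any fixed distance of it.

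If $Z$ is a wall, the two ends give two fields $\xi_\pm$. Their difference is a Killing field bounded by $C\psi_B$ along $B$. Its tangential part $K$ is a Killing field of $B$, so $\Delta_B|K|\ge2\lambda|K|$ where $K\ne0$. Its normal component $f$ satisfies the Jacobi equation $\Delta_Bf=mf$. Both vanish by Lemma~\ref{l:max} and (b). A Killing field vanishing on a hypersurface is zero, so $\xi_+=\xi_-$.

In all cases, then, $|\xi|\le C\psi$ on $Z$, and $\Delta|\xi|\ge m|\xi|$ where $\xi\ne0$. By Lemma~\ref{l:max}, $\xi=0$ and $k=0$.
\end{proof}

\section{Gluing in codimensions one and two}\label{s:glue}

For a complete metric $g$, let $\mathfrak b(g)$ be the supremum over all points $p$ of the larger of $|\Rm|(p)$ and $1/\vol B(p,1)$. Fix $C_n$ which bounds $\mathfrak b$ for all the models and for the limits in Proposition~\ref{p:H}.

Let $g$ be a Poincar\'e--Einstein metric on $X$, and let $K\subset X^\circ$ be compact. A regular Poincar\'e--Einstein metric $g'$ on a manifold containing a neighbourhood of $K$ is an \emph{$\ve$-continuation of $(g,K)$} if
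\[
\|g'-g\|_{C^{2,1/2}(K)}<\ve,\qquad \mathfrak b(g')<\max(\mathfrak b(g),C_n)+\ve .
\]

\begin{proposition}\label{p:glue}
Let $g$ be a regular Poincar\'e--Einstein metric on $X$, let $K\subset X^\circ$ be compact, and let $\ve>0$. Let $X'$ be a connected manifold obtained by attaching $N\times D^q$ to $X$ along a given embedding $\Sigma\times D^q\subset\db X$, where $\Sigma=\db N$. Suppose that either
\begin{enumerate}[label=\emph{(\alph*)}]
\item $q=2$ and $N$ is any compact $(n-2)$-manifold \emph{(}here $X$ and $\Sigma$ may be empty\emph{)}, or
\item $q=1$, $\Sigma=S^{m-1}$, and $N$ is $H_T$ with its hyperbolic ball removed, for $T$ sufficiently large.
\end{enumerate}
Then $X'$ carries an $\ve$-continuation of $(g,K)$.
\end{proposition}

The proof occupies the rest of this section. Constants do not depend on $T$. Fix a smooth function $\chi\colon\br\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

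\subsection{The approximate metrics}

Denote the defining function of $X$ by $x_0$, and write $g=x_0^{-2}(dx_0^2+\gamma)+e$ near $\db X$. Take Fermi coordinates $x\in\br^q$ about $\Sigma$ in $\db X$, with a framing homotopic to the given one. Then $\gamma=\gamma_\Sigma+|dx|^2+\gamma_1$, where $\gamma_1$ vanishes at the points of $\Sigma$. After rescaling, these coordinates are defined for $x_0,|x|<2$. Introduce $\tau$ and $t$ by
\[
x_0=e^{-\tau}/\cosh t,\qquad |x|=e^{-\tau}|\tanh t| .
\]
For $q=1$, $t$ has the sign of $x$. For $q=2$, $t\ge0$ and $\vartheta$ is the polar angle of $x$. The reference metric $g_0=x_0^{-2}(dx_0^2+|dx|^2+\gamma_\Sigma)$ becomes
\[
g_0=dt^2+\sinh^2t\,d\vartheta^2+\cosh^2t\,(d\tau^2+e^{2\tau}\gamma_\Sigma),
\]
where the second term is omitted if $q=1$.

Let $g_T=g$ outside $\{\tau\ge T\}$, and let $g_T=g_0+\chi(\tau-T)(g-g_0)$ for $T\le\tau\le2T$. Put $\chi_T=\chi(\tau/T-2)$. We continue $g_T$ as follows.

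In case (a), let $b=d\tau^2+f^2\gamma_\Sigma$ for $\tau\le3T$, where $f'/f=\chi_T$ and $f(0)=1$. At $\tau=3T$ attach $(N,f(3T)^2b_N)$, where $b_N$ is a fixed metric which is a product near its boundary $(\Sigma,\gamma_\Sigma)$. Let $\kappa=\chi_T^2$, extended by zero over $N$. Define $g_T$ by \eqref{eq:bh}, with this metric $b$ and this function $\kappa$.

In case (b), for $\tau\le3T$ let $g_T$ continue as $dt^2+\cosh^2t\;b$, where
\[
b=d\tau^2+\chi_Te^{2\tau}\gamma_\Sigma+(1-\chi_T)\sinh^2\tau\;g_{S^{m-1}} .
\]
At $\tau=3T$ attach the complement in $H_T$ of the hyperbolic ball of radius $3T$, and use \eqref{eq:approxwall} over it.

In both cases we obtain a metric $g_T$ on the interior of a manifold $X_T$. It is diffeomorphic to $X'$ by a map which is the identity near $K$, and $g_T=g$ near $K$ for large $T$. Extend $\tau$ by the constant $3T$ over the attached piece. The region $\{\tau\ge1\}$ is $\br^q\times B_T$, where $B_T\cong N$, and we denote the projection to $B_T$ by $\pi$.

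We choose the compactification of $X_T$ as follows. The function $e^{-|t|}=x_0/(e^{-\tau}+|x|)$ is odd in $x_0$, and $\tau$ is even. So we may take $z=e^{-|t|}$ for $\tau,|t|\ge1$, and $z=x_0$ away from $\Sigma$, joined independently of $T$. Outside $\{\tau\ge2T\}$, let $\bar g_T$ be $z^2g_T$ with the term containing $e$ removed. For $\tau\ge T+1$, Lemma~\ref{l:ode} and \eqref{eq:bh} give $g_T=z^{-2}(dz^2+\gamma_T)+O(z^2)$ near the boundary, and there we take $\bar g_T=dz^2+\gamma_T$. We patch the two choices by a cutoff in $\tau$. The tensor $z^2x_0^{-2}\gamma_1$ is even, and its derivatives with respect to $z^2g_0$ are bounded by multiples of $e^{-\tau}$. Also $e=O(e^{-3\tau/2}z^{3/2})$. We arrive at the following properties.

\begin{enumerate}[label=(\Alph*)]
\item The doubles of $(X_T,\bar g_T)$ have uniformly bounded geometry. The function $z$ is bounded with all derivatives and is uniformly comparable to the distance from the boundary. The metrics $g_T$ and $z^{-2}\bar g_T$ are uniformly equivalent, and the constants in \eqref{eq:AH} and \eqref{eq:smooth} are uniform.
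\item Every pointed limit of $(X_T^\circ,g_T,p_T)$ is $(X^\circ,g)$, or hyperbolic space, or is covered by a model. The last alternative holds whenever $z(p_T)$ is bounded from below and $\tau(p_T)\to\infty$. The convergence can then be realised by maps which are the identity on the factor $\br^q$.
\item $\|E(g_T)\|_{\cC^0}\to0$.
\end{enumerate}

For (B), note that $\chi_T$ becomes locally constant and the rescaled metrics on $\Sigma$ become flat. In case (a) the base therefore converges to the space form of curvature $-\lim\kappa$. In case (b) it converges to hyperbolic space, or else Proposition~\ref{p:H} applies. For (C), note that $E(g_T)$ vanishes outside $\{\tau\ge T\}$, and on that set it is $O(z^2)+O(e^{-3T/2}z^{3/2})$ by \eqref{eq:conf}. By (B), it tends to zero with all derivatives on every set $\{z\ge\mathrm{const}\}$.

\subsection{The linear estimate}

All operators now refer to $g_T$.

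\begin{lemma}\label{l:onto}
For large $T$, every $f_0\in\cC^0$ can be written as $Lh+2E'u$, where $h\in\cC^2$, $u$ is a boundary variation, and $\|h\|_{\cC^2}+\|\bar u\|_{C^{3,1/2}}\le C\|f_0\|_{\cC^0}$.
\end{lemma}

\begin{proof}
\emph{Step 1: duality.} Put $w=z^{3/2}$. We have $2\mathring R\le2+Cz$. If $\Psi>0$ has two bounded logarithmic derivatives with respect to $\bar g_T$, then
\begin{equation}\label{eq:barrier}
\big|\Delta(z^s\Psi)-s(s-m)z^s\Psi\big|\le Cz\cdot z^s\Psi .
\end{equation}
Note that $s(m-s)>\frac{17}8$ both for $s=\frac32$ and for $s=\nu$. So there are $z_1,c>0$ and a smooth bounded function $\Lambda(z)\ge0$, supported in $\{z\ge z_1\}$, such that $\Lambda-2\mathring R-\Delta w/w\ge c$.

Solving Dirichlet problems on an exhaustion, and using Lemma~\ref{l:max}, we get an inverse $G$ of $L+\Lambda$ which is uniformly bounded on $wL^\infty$. By interior estimates it is uniformly bounded from $wL^\infty$ to $\cC^1$ and from $\cC^0$ to $\cC^2$. Being symmetric, $G$ is also bounded for the predual norm $\|k\|_1=\int w|k|$.

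It suffices to solve
\begin{equation}\label{eq:f}
f-\Lambda Gf+2E'u=f_0
\end{equation}
with uniform bounds on $f\in wL^\infty$ and $\bar u\in C^{3,1/2}$. Indeed, \eqref{eq:f} then bounds $f$ in $\cC^0$, and we take $h=Gf$. Put
\[
\|k\|_*=\sup\Big\{\int\langle k,2E'u\rangle:\ \|\bar u\|_{C^{3,1/2}}\le1\Big\}\le C\|k\|_1 .
\]
As $f$ and $\bar u$ range over the unit balls, the left-hand sides of \eqref{eq:f} form a convex, weak-$*$ compact subset of $wL^\infty$. By the Hahn--Banach theorem, it is enough to show that
\[
\|k_0\|_1\le C\big(\|k_0-G\Lambda k_0\|_1+\|k_0\|_*\big)
\]
for all smooth compactly supported $k_0$.

Suppose this fails along a sequence $T\to\infty$. Normalise $\|k_0\|_1=1$ and put $k_T=G\Lambda k_0$. Then $k_T$ is smooth, $k_T\in wL^\infty$, and $Lk_T=\Lambda(k_0-k_T)$ is supported in $\{z\ge z_1\}$. Moreover, for some positive numbers $\ve_T\to0$,
\begin{equation}\label{eq:bad}
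\|k_T\|_1\to1,\qquad\|Lk_T\|_1+\|k_T\|_*\le\ve_T,\qquad\int_{\{z\ge z_1\}}|k_T|\ge c>0 .
\end{equation}
The last inequality follows from $\|k_T\|_1\le C\|\Lambda k_0\|_1$.

\emph{Step 2: a majorant.} Let $\varpi\ne0$ be a finite, compactly supported positive measure on $X_T^\circ$. Smooth it at a fixed small scale, and apply $(1-\Delta)^{-1}$. The resulting function $\psi>0$ satisfies
\begin{equation}\label{eq:psi}
\begin{gathered}
\int\psi\le C\varpi(X_T),\qquad\Delta\psi\le\psi,\\
\varpi(B(p,1))\le C\psi(p),\qquad|\n^i\psi|\le C\psi\quad(i\le3),
\end{gathered}
\end{equation}
with constants independent of $\varpi$. The third inequality is the local lower bound for the Green function. It implies $|\Delta\psi|\le C\psi$, and the fourth follows from the Harnack inequality and interior estimates.

Take a partition of unity $\phi_j$ on $X_T$ by even functions with bounded derivatives, whose supports are $\bar g_T$-small and have bounded overlap. Choose points $y_j\in\operatorname{supp}\phi_j$ with $z(y_j)$ bounded from below, and put $\Psi=\sum_j\psi(y_j)\phi_j$. Then $\Psi$ has bounded logarithmic derivatives with respect to $\bar g_T$. It is comparable to $\psi$ on every set $\{z\ge\mathrm{const}\}$.

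By \eqref{eq:barrier}, there is $z_2>0$, independent of $\varpi$, such that on $\{z\le z_2\}$
\[
2\mathring R\le\tfrac{17}8,\qquad\Delta(z^\nu\Psi)\le-\tfrac{17}8z^\nu\Psi,\qquad\Delta w\le-\tfrac{35}{16}w .
\]
We also require this set to be at distance more than one from $\{z\ge z_1\}$.

We now choose $\varpi$. Let $\sigma_j$ be the supremum of $\int\langle k_T,E'(\phi_ju)\rangle$ over $\|\bar u\|_{C^{3,1/2}}\le1$. Testing with sums $\sum_j\phi_ju_j$ shows that $\sum_j\sigma_j\le C\ve_T$. Let $Q$ be the $1$-neighbourhood of $\{z\ge z_2\}$, let $[y_j]$ be the unit mass at $y_j$, and put
\[
\varpi=|k_T|\,\vol|_Q+\ve_T^{-1}\Big(|Lk_T|\,\vol+\sum\nolimits_j\sigma_j\,[y_j]\Big).
\]
Its mass is bounded. Hence $\int\psi$, $\sup\psi$ and $\sup\Psi$ are bounded. On $\{z=z_2\}$, interior estimates and \eqref{eq:psi} give $|k_T|\le C\Psi$. Lemma~\ref{l:max}, applied to $|k_T|-Cz^\nu\Psi$ with the comparison function $w$, yields
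\begin{equation}\label{eq:decay}
|k_T|\le Cz^\nu\Psi\qquad\text{on }\{z\le z_2\}.
\end{equation}
Below we pass to subsequences freely. We use the fact that local $L^1$ bounds on a tensor and on its image under $L$ give compactness in $L^1_{\mathrm{loc}}$.

\emph{Step 3: no mass remains on $X$.} Let $k$ be an $L^1_{\mathrm{loc}}$ limit of $k_T$ on $X^\circ$. Then $Lk=0$ and $\int w|k|<\infty$. As $x_0\le Cz$, cutting off near the boundary shows that $k$ annihilates $Lh$ for every $h$ in the space $\cC^2$ of $X$.

By \eqref{eq:bad} and \eqref{eq:decay}, $k$ annihilates $E'u$ for smooth boundary variations $u$ of $X$ supported away from $\Sigma$. For an arbitrary smooth $u$, the tensors $(1-\chi(\tau-j))u$ are boundary variations of bounded $C^3$ norm for the new compactification. Their images under $E'$ are therefore bounded by $Cw$, and they are supported in $\{\tau\ge j\}$. Letting $j\to\infty$, we see that $k$ annihilates $E'u$.

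Since $g$ is regular, $k=0$. By \eqref{eq:bad}, there are thus numbers $\tau_T\to\infty$ such that
\begin{equation}\label{eq:far}
\int_{\Omega_T}|k_T|\ge c/2,\qquad\Omega_T=\{z\ge z_1,\ \tau\ge\tau_T\}.
\end{equation}

\emph{Step 4: passing to a model.} In case (a), put $\psi_B=0$. In case (b), regard $B_T$ as the hypersurface $\{t=0\}$, and solve $(\lambda-\Delta_{B_T})\psi_B=\psi|_{B_T}$ with zero boundary values. Then $\int_{B_T}\psi_B\le C$. As in \eqref{eq:psi}, on $\{\tau\ge3\}$ we have $\psi\le C\psi_B$ and $|\n^i\psi_B|\le C\psi_B$ for $i\le3$.

The integral of $\psi+\psi_B\circ\pi$ over $\Omega_T$ is bounded. Comparing with \eqref{eq:far}, we find $p_T\in\Omega_T$ such that
\begin{equation}\label{eq:point}
\int_{B(p_T,1)}|k_T|\ge c'\big(\psi(p_T)+\psi_B(\pi p_T)\big),\qquad c'>0 .
\end{equation}
Divide $k_T,\psi,\Psi,\psi_B$ by $\psi(p_T)$, take the limit based at $p_T$, and lift it to the model $Z$ given by (B). We keep the same letters for the limits, and write $k$ for the limit of $k_T$.

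The limits exist by \eqref{eq:psi}, \eqref{eq:decay} and \eqref{eq:point}, and $k\ne0$ by \eqref{eq:point}. The factor $\ve_T^{-1}$ in $\varpi$ shows that the rescaled $Lk_T$ and $\sigma_j$ tend to zero locally. Hence $Lk=0$ and $|k|\le Cz^\nu\Psi$. Condition \eqref{eq:orth} also holds, by \eqref{eq:decay} and dominated convergence.

By \eqref{eq:barrier}, $\Delta\Psi\le\Psi$ where $z$ is small, and $\Delta\Psi\le C\psi$ elsewhere. So for large $A$, the function $\Psi+A\psi$ satisfies condition (a) of Proposition~\ref{p:van}. If $Z$ is a wall, a multiple of $\psi_B$ satisfies condition (b). That proposition gives $k=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{p:glue}}

For fixed $T$, bounded sets of $C^{3,1/2}$ are precompact in $C^3$. So there is a finite-dimensional space $\mathcal U_T$ of smooth boundary variations which approximates the unit ball of $C^{3,1/2}$ boundary variations as well as we wish in $C^3$. Give $\mathcal U_T$ the $C^3$ norm of $\bar u$. By Lemma~\ref{l:onto}, \eqref{eq:smooth} and iteration, the operator
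\begin{equation}\label{eq:op}
\cC^2\times\mathcal U_T\to\cC^0,\qquad(h,u)\mapsto Lh+2E'u,
\end{equation}
is onto, with uniformly bounded preimages. Put $g'=g_T+u+h$ and
\[
\Phi(h,u)=2E(g')+2\delta^*_{g'}\beta_{g_T}h .
\]
By (A), $\Phi$ has uniformly bounded second derivative near zero. By (C) and \eqref{eq:ident}, $\Phi(0)\to0$, and the difference between $d\Phi(0)$ and \eqref{eq:op} tends to zero. The usual iteration for maps with surjective differential \cite{Gr} gives a zero $(h,u)$ of $\Phi$ whose norm tends to zero as $T\to\infty$.

The equation $\Phi=0$ is elliptic in $h$, and $u$ is smooth. So $h$ is smooth and $h=O(z^{3/2})$, which means that $g'$ is asymptotically hyperbolic. Let $\omega=\beta_{g_T}h$. The Bianchi identity for $g'$ and \eqref{eq:ident} give $\n^*\n\omega=\Ric_{g'}\omega$. As $\Ric_{g'}<0$ and $\omega$ tends to zero at infinity, $\omega=0$. Thus $g'$ is Einstein.

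The operator \eqref{eq:op} for $g'$ is a small perturbation of that for $g_T$, so $g'$ is regular. Finally, $g'-g_T\to0$ uniformly in $C^{2,1/2}$. Together with (B), this shows that $g'$ is an $\ve$-continuation of $(g,K)$ for large $T$. \qed

\section{Handle decompositions. Proofs of Theorems~\ref{th:open} and~\ref{th:compact}}\label{s:top}

Since $n\ge4$, homotopic systems of disjoint properly embedded arcs in an $n$-manifold are ambient isotopic, by general position. So removing arcs which are homotopic into the boundary gives a drilling. If the homotopies avoid a compact set $K$ in the interior, the identification can be taken to fix a neighbourhood of $K$. A drilling can be placed in an arbitrarily thin collar, and away from the attaching region of any given handle.

\begin{lemma}\label{l:handles}
Let $g$ be a regular Poincar\'e--Einstein metric on a connected manifold $X$, let $K\subset X^\circ$ be compact, and let $\ve>0$. If $X'$ is obtained from $X$ by attaching handles of indices between $1$ and $n-1$, then some drilling of $X'$ carries an $\ve$-continuation of $(g,K)$.
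\end{lemma}

\begin{proof}
As drilling commutes with attaching handles, it is enough to treat one handle $D^j\times D^{n-j}$. If $j=n-2$, apply Proposition~\ref{p:glue}(a) with $N=D^{n-2}$.

Let $j<n-2$. The complement of an unknotted arc in $D^{n-j}$ is $S^{n-j-2}\times D^2$. Apply Proposition~\ref{p:glue}(a) to the corresponding part $N\times D^2$ of the handle, where $N=D^j\times S^{n-j-2}$. The missing part is a handle of index $n-1$ whose cocore is that arc in $\{0\}\times D^{n-j}$. The arc is homotopic into $\db X'$ inside the handle, so we have obtained a drilling of $X'$. This proves the lemma when all the indices are at most $n-2$.

Let $j=n-1$, and let $D$ be the core disc. Take $T$ as in Proposition~\ref{p:glue}(b). Since $H_T$ embeds in $S^n$, we can form the connected sum $N=D\# H_T$ inside a small ball $\mathcal B$ centred on $D$. The hypersurface $N$ divides $\mathcal B$ into exactly two components, each containing one open hemisphere of $\db\mathcal B$. By Proposition~\ref{p:glue}(b), the manifold $X_1=X\cup(N\times D^1)$ carries an $\ve/2$-continuation of $(g,K)$. Adding a collar to $X'$, we regard $X_1$ as a subset of its interior.

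Every component of $X'\setminus X_1^\circ$ meets both $\db X_1$ and $\db X'$. So this cobordism has a decomposition into handles of indices between $1$ and $n-1$, in increasing order. Let $X_2$ be the union of $X_1$ and the handles of index at most $n-2$. By the first part of the proof, a drilling of $X_2$ carries an $\ve$-continuation of $(g,K)$.

It remains to see that $X_2$ is a drilling of $X'$. It is obtained from $X'$ by removing the cocores of the remaining handles, and these arcs avoid $X\cup N$. Whenever such an arc crosses $\mathcal B$, it enters and leaves through the same hemisphere. It can therefore be homotoped inside $\mathcal B$ so as to avoid $D$. Since $X'\setminus(X\cup D)$ deformation retracts onto $\db X'$, each arc is homotopic into $\db X'$ away from $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:compact}]
By Proposition~\ref{p:glue}(a) with $X=\varnothing$, the manifold $S^{n-2}\times D^2$, a drilling of the ball, has a regular Poincar\'e--Einstein metric. Every compact connected manifold with non-empty boundary is obtained from the ball by attaching handles of indices between $1$ and $n-1$. Apply Lemma~\ref{l:handles}.
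\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:open}]
Call a compact connected smooth domain in $M$ \emph{full} if no component of its complement is relatively compact. Every compact set lies in the interior of a full domain. If $X\subset X'^\circ$ are both full, each component of $X'\setminus X^\circ$ meets both $\db X$ and $\db X'$. So $X'$ is obtained from $X$ by attaching handles of indices between $1$ and $n-1$. A drilling of a full domain is full.

Let $X_1$ be a copy of $S^{n-2}\times D^2$ in a coordinate ball. It is full, and it has a regular Poincar\'e--Einstein metric $g_1$ with $\mathfrak b(g_1)<C_n+1$. Fix $o\in X_1^\circ$ and an exhaustion of $M$ by compact sets $M_j$, and put $X_0=\varnothing$.

Suppose $(X_j,g_j)$ has been constructed. Choose a compact domain $K_j\subset X_j^\circ$ containing $X_{j-1}$ and the closed $g_j$-ball of radius $j$ about $o$. Choose a full domain containing $X_j\cup M_j$ in its interior. By Lemma~\ref{l:handles}, it has a drilling $X_{j+1}$ which carries an $\ve_j$-continuation $g_{j+1}$ of $(g_j,K_j)$, with $\ve_j$ as small as we wish. We place the drilling so that $X_j\cup M_j\subset X_{j+1}^\circ$.

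The sets $K_j$ exhaust $M$. If the $\ve_j$ decrease fast enough, the metrics $g_j$ converge in $C^{2,1/2}_{\mathrm{loc}}$ to a metric $g$ on $M$ such that
\[
\Ric_g=-(n-1)g,\qquad g\ge\tfrac14g_j\ \text{ on }K_j\text{ for all }j .
\]
Any curve from $o$ which leaves $K_j$ has $g$-length at least $j/2$. Hence $g$ is complete. Taking $\sum_j\ve_j<1$, we also have $\mathfrak b(g)\le C_n+2$, and this bounds the injectivity radius from below \cite{CGT}.

A $C^2$ Einstein metric is real analytic in harmonic coordinates \cite{DK}. These coordinates define a smooth structure which is $C^3$-compatible with that of $M$, and is therefore diffeomorphic to it. Pulling back by a diffeomorphism gives the required smooth metric on $M$.
\end{proof}

\begin{remark}
The conformal infinity in Theorem~\ref{th:compact} is produced by the construction and is not prescribed. We do not know whether the drilling in that theorem can always be omitted.
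\end{remark}

\begin{thebibliography}{99}

\bibitem{AN} D.~Alekseevsky and Y.~Nikolayevsky, \emph{Einstein extensions of Riemannian manifolds}, arXiv:1810.08904.

\bibitem{An1} M.~T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. \textbf{73} (2006), 219--261.

\bibitem{An2} M.~T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. \textbf{18} (2008), 305--366.

\bibitem{AH} M.~T. Anderson and M.~Herzlich, \emph{Unique continuation results for Ricci curvature and applications}, J. Geom. Phys. \textbf{58} (2008), 179--207.

\bibitem{BG} M.~S. Baouendi and C.~Goulaouic, \emph{Cauchy problems with characteristic initial hypersurface}, Comm. Pure Appl. Math. \textbf{26} (1973), 455--475.

\bibitem{Bes} A.~L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{Bi1} O.~Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).

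\bibitem{Bi2} O.~Biquard, \emph{Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. \textbf{15} (2008), 1091--1099.

\bibitem{BH} O.~Biquard and M.~Herzlich, \emph{Analyse sur un demi-espace hyperbolique et poly-homog\'en\'eit\'e locale}, arXiv:1002.4106.

\bibitem{BL} C.~B\"ohm and R.~A. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. \textbf{36} (2023), 591--651.

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

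\bibitem{DK} D.~DeTurck and J.~Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981), 249--260.

\bibitem{FP} J.~Fine and B.~Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. \textbf{33} (2020), 991--1038.

\bibitem{GL} C.~R. Graham and J.~M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. \textbf{87} (1991), 186--225.

\bibitem{Gr} L.~M. Graves, \emph{Some mapping theorems}, Duke Math. J. \textbf{17} (1950), 111--114.

\bibitem{GT} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987), 1--12.

\bibitem{GS} M.~J. Gursky and G.~Sz\'ekelyhidi, \emph{A local existence result for Poincar\'e--Einstein metrics}, arXiv:1712.04017.

\bibitem{KN} S.~Kobayashi and K.~Nomizu, \emph{Foundations of differential geometry, Vol.~I}, Interscience, New York, 1963.

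\bibitem{La} J.~Lauret, \emph{Einstein solvmanifolds and nilsolitons}, Contemp. Math. \textbf{491} (2009), 1--35.

\bibitem{Lee} J.~M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006), no.~864.

\bibitem{Lo} J.~Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. (2) \textbf{140} (1994), 655--683.

\bibitem{MW} M.~Martinez Wagner, \emph{A splitting theorem for Einstein manifolds with symmetries}, arXiv:2611.09257.

\bibitem{MP} R.~Mazzeo and F.~Pacard, \emph{Maskit combinations of Poincar\'e--Einstein metrics}, Adv. Math. \textbf{204} (2006), 379--412.

\bibitem{Ne} E.~Nelson, \emph{Analytic vectors}, Ann. of Math. (2) \textbf{70} (1959), 572--615.

\bibitem{Sc} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) \textbf{17} (1978), 555--565.

\bibitem{Th} A.~Thompson, \emph{Inhomogeneous deformations of Einstein solvmanifolds}, J. London Math. Soc. (2) \textbf{109} (2024).

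\bibitem{WY} E.~Witten and S.-T. Yau, \emph{Connectedness of the boundary in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. \textbf{3} (1999), 1635--1655.

\bibitem{Yau} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. \textbf{28} (1975), 201--228.

\end{thebibliography}

\end{document}
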